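\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathscr{E}}
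\newcommand{\ep}{\varepsilon}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\begin{document}

\title[Quartic del Pezzo surfaces containing a line]{Manin's conjecture with a power saving for quartic del Pezzo surfaces containing a line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant and a power-saving error term, for every quartic del Pezzo surface over a number field that contains a line. The proof also covers every quintic del Pezzo surface.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Introduction}
Let $X$ be a Fano variety of Picard rank $\rho$ over a number field $k$. Manin's conjecture \cite{FMT89} concerns the number $N(U,B)$ of rational points of anticanonical height at most $B$ in a suitable open subset $U$. For del Pezzo surfaces it is expected to hold in the strong form
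\begin{equation}\label{strong}
N(U,B)=B\,P(\log B)+O(B^{1-\delta}),
\end{equation}
where $\delta>0$ and $P$ is a polynomial of degree $\rho-1$, whose leading coefficient is the constant of Peyre \cite{Pey95}. In degree at least $6$ the surfaces are toric, and are covered by \cite{BT98,CLT01}.

In degree $5$ the leading term was found by de la Bret\`eche \cite{dlB02} for the split surface over $\Q$, and by de la Bret\`eche and Fouvry \cite{dlBF04} for one non-split surface. Browning \cite{Bro22} improved the error term in the split case. Bernert and Derenthal \cite{BD25} treated that case over number fields, and with Wilsch \cite{BDW26} they allowed arbitrary heights. Our starting point is the theorem of Heath-Brown and Loughran \cite[Thm.~1.2]{HBL25} that $N(U,B)\sim cB\log B$ for the blow-up of $\P^2_\Q$ in a closed point of degree $4$ with Galois group $A_4$ or $S_4$.

In degree $4$ the leading term has been obtained for one surface, by de la Bret\`eche and Browning \cite{dlBB11}. Browning and Sofos \cite{BS19} found the order of magnitude over $\Q$ when there is a conic bundle. Without a conic bundle one has Salberger's bound $O(B^{3/2+\ep})$ over $\Q$ \cite{Sal23}, and a conditional bound $O(B^{5/4+\ep})$ of Glas and Hochfilzer \cite{GH24}. None of these papers saves a power of $B$ in an asymptotic formula.

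We prove \eqref{strong} for the blow-up of the plane in four or five points in general position, whatever the Galois action. Call an adelic metric \emph{Lipschitz} if, for each non-vanishing local section $s$, the function $\log\|s\|_v$ is locally Lipschitz for archimedean $v$ and locally constant for finite $v$. The usual heights, including that of \cite{HBL25}, come from such metrics.

\begin{theorem}\label{main}
Let $X$ be a smooth del Pezzo surface over a number field $k$. Assume either that $X$ has degree $4$ and contains a line defined over $k$, or that $X$ has degree $5$. Let $U$ be the complement of the lines, and let $H$ be the anticanonical height given by a Lipschitz metric. Then \eqref{strong} holds for some $\delta>0$ and some polynomial $P$ of degree $\rho-1$. The leading coefficient of $P$ is Peyre's constant $\alpha(X)\tau(X)$.
\end{theorem}

The quartic surfaces here are exactly the blow-ups of $\P^2_k$ in a Galois stable set of five points in general position. They include all split quartic del Pezzo surfaces. At the other extreme, the blow-up in a closed point of degree $5$ has no conic bundle, and for it we obtain
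\begin{equation}\label{example}
N(U,B)=\tfrac23\tau(X)B\log B+cB+O(B^{1-\delta}).
\end{equation}
Any adelic metric is a uniform limit of Lipschitz ones. So the leading term is correct for every metric, and $U(k)$ is equidistributed by \cite[Prop.~3.3]{Pey95}.

We deduce Theorem \ref{main} from the following result.

\begin{theorem}\label{zeta}
In the setting of Theorem \ref{main}, the series $Z(s)=\sum_{x\in U(k)}H(x)^{-s}$ continues meromorphically to a half-plane $\Re s>1-\delta$. Its only pole there is at $s=1$, where $Z(s)\sim(\rho-1)!\,\alpha(X)\tau(X)(s-1)^{-\rho}$. Moreover $Z(s)\ll|s|$ for $1-\delta<\Re s\le2$ and $|s-1|\ge1$.
\end{theorem}

For the proof we work with all the heights at once, as proposed by Peyre \cite{Pey21}. Let $V=\Hom(\Pic X,\R)$, with the measure for which $\Hom(\Pic X,\Z)$ has covolume $1$. Let $\cE\subset V$ be the dual of the effective cone, and put $\kappa(\beta)=\langle-K_X,\beta\rangle$. Extend $-K_X$ to a basis of $\Pic X\otimes\Q$, and choose Lipschitz metrics on the other members. This gives a logarithmic height $\h:X(k)\to V$ with $\kappa(\h(x))=\log H(x)$. For a Lipschitz function $\psi$ supported in the unit ball of $V$ we set
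\[
n_\psi(\beta)=e^{-\kappa(\beta)}\sum_{x\in U(k)}\psi(\h(x)-\beta).
\]
We write $\|\psi\|$ for the sum of the supremum of $|\psi|$ and its Lipschitz constant.

\begin{theorem}\label{boxes}
We have $n_\psi(\beta)\ll\|\psi\|$ for all $\beta\in V$. For every $\beta^*\in\cE$ outside a certain finite union of hyperplanes, there are $\delta>0$ and an open cone containing $\beta^*$ on which
\begin{equation}\label{boxasymp}
n_\psi(\beta)=\tau(X)\int_V\psi(t)e^{\kappa(t)}\d t+O\big(\|\psi\|e^{-\delta\kappa(\beta)}\big).
\end{equation}
If $X$ is quartic, the same holds when $\beta^*$ is intersection with $-K_X$.
\end{theorem}

In the remaining directions we do not evaluate $n_\psi$. It is enough to know that it is nearly constant along one vector.

\begin{theorem}\label{invariance}
For every non-zero $\beta^*\in\cE$ there are $\delta>0$, a vector $\bb\in V$ with $\kappa(\bb)=1$, and an open cone containing $\beta^*$ on which
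\[
n_\psi(\beta+u\bb)=n_\psi(\beta)+O\big(\|\psi\|e^{-\delta\kappa(\beta)}\big)\qquad(0\le u\le1).
\]
\end{theorem}

We cover $\cE$ by finitely many chambers. In each of them we write $U$ as a quotient of an open subset of a product of projective lines, and count primitive vectors in lattices of rank two. On a wall between chambers the lattices have only boundedly many relevant vectors. In \cite{HBL25} the range where two methods meet is discarded by means of an upper bound, but for \eqref{strong} this is not possible. In the example \eqref{example} the wall consists of the points whose image in $\P^2$ has height about $H(x)^{3/4}$, and their number has order $B$.

For a quartic surface all the walls contain the ray through $-K_X$. The last assertion of Theorem \ref{boxes} is therefore the heart of the matter. Near this ray our lattices fill out closed orbits of $\SL_2$ of large volume, inside a homogeneous space for $\SL_2$ over a quintic algebra. Such orbits equidistribute at a polynomial rate, by a theorem of Einsiedler, Margulis and Venkatesh \cite{EMV09}.

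Several other ingredients have a history. Choosing between complementary conic fibrations goes back to Salberger (see \cite{dlBB11}). Chambers attached to birational contractions are used over function fields by Das, Lehmann, Tanimoto and Tosteson \cite{DLTT25} and by Tanimoto \cite{Tan26}. Our quotient constructions are known \cite{Sko01,Muk04}, and reflect the description of a quartic del Pezzo surface by parabolic bundles \cite{Cas15}. Counting orbits by averaging over $G(\A)/G(k)$ is the method of Siegel and Weil \cite{Wei82}, and is also familiar from the work of Bhargava. Lemma \ref{cusp} follows Eskin and Margulis \cite{EM04}, and the change of level in Proposition \ref{orbits} uses a device of Venkatesh \cite{Ven10}.

We do not compute $\delta$. Nor do we prove anything about quartic surfaces without a line. The line is what produces the action of $\SL_2$, and we have found no substitute for it.

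\subsection{Notation and conventions}
Throughout, $X$ is as in Theorem \ref{main}. We write $\O$ and $\A$ for the integers and adeles of $k$. For each place $v$ we embed $\bar k$ in $\bar k_v$, and extend to $\bar k_v$ the normalised absolute value $|\cdot|_v$. The norm $\|\cdot\|_v$ on $\bar k_v^2$ is the maximum norm. The letter $p$ denotes a finite place, with uniformiser $\varpi$ and residue field $\F_p$ of order $q$. We view $V$ as the space of Galois invariant linear forms on $\Pic\bar X$.

Implied constants may depend on $k$, $X$, the metrics, $\ep$, and the direction $\beta^*$ once it is chosen. The positive number $\delta$ may change from line to line. By linearity we assume $\|\psi\|\le1$ until \S\ref{sec:end}.

\section{Preliminaries}

\subsection{Geometry}
Let $F=F_1\times\dots\times F_r$ be a product of finite extensions of $k$. Put $n_j=[F_j:k]$, $n=\sum n_j$, $I_j=\Hom_k(F_j,\bar k)$ and $I=\bigsqcup I_j$. Let $Y_j$ be the Weil restriction of $\P^1$ from $F_j$ to $k$, and let $Y=\prod Y_j$. A point $y\in Y$ has coordinates $y_i\in\P^1$ for $i\in I$.

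A \emph{presentation} of $X$ consists of such an algebra, a group $G$ acting on $Y$, an open set $Y^s\subset Y$, and a $G$-torsor $\pi:Y^s\to S$, of one of the following types. Each comes with classes of conics $Q_i\in\Pic\bar X$ for $i\in I$.

\smallskip\noindent\emph{Type I.} Here $n=5$, the group $G=\PGL_2$ acts diagonally, and $Y^s$ is the set where no three coordinates are equal. The quotient $S$ is a quintic del Pezzo surface, and $X=S$. Every quintic del Pezzo surface arises in this way, since the split surface $\overline M_{0,5}$ has automorphism group $S_5$ (see \cite[\S3.1]{Sko01}). The class $Q_i$ is the fibre of the map forgetting $y_i$.

\smallskip\noindent\emph{Type II.} The data are as in type I, but $X$ is the blow-up of $S$ at $\pi(\theta)$, where $\theta\in F$ has distinct conjugates $\theta_i$. We write $C$ for the exceptional curve.

\smallskip\noindent\emph{Type III.} Here $n\in\{4,5\}$, and $X=S$ is the blow-up of $\P^2$ in the conjugates $P_i$ of a vector in $F^3$. Write $L$ for the class of a line in the plane, $E_i$ for the exceptional curves, $E=\sum E_i$, and $Q_i=L-E_i$. Let $\Lambda\subset F$ be the kernel of $y\mapsto\sum y_iP_i$. Any three $P_i$ are independent, so any $n-3$ of the $y_i$ form a system of coordinates on $\Lambda$. Hence $\Lambda$ contains a unit of $F$, and after rescaling the $P_i$ we may assume $1\in\Lambda$. The group $G$ consists of the maps
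\[
g:y\mapsto ay+\ell,\qquad a=a(g)\in\mathbb G_m,\quad\ell\in\Lambda.
\]
The set $Y^s$ consists of the points that have at most one infinite coordinate and agree with no element of $\Lambda$ in $n-1$ coordinates.

\begin{lemma}\label{torsor}
In type III the map $y\mapsto[\sum y_iP_i]$ extends to a $G$-torsor $\pi:Y^s\to X$, and $\pi^{-1}(E_i)$ is given by $y_i=\infty$. In every type, $Y^s(k')\to S(k')$ is surjective for all fields $k'\supset k$.
\end{lemma}

\begin{proof}
For the first part we work over $\bar k$. Fix $i$, and let $\Lambda'\subset\mathbb A^{n-1}$ be the image of $\Lambda$ on forgetting $y_i$. Then $\mathbb A^{n-1}\setminus\Lambda'$ is a $G$-torsor over the pencil of lines through $P_i$. On $(\mathbb A^{n-1}\setminus\Lambda')\times\P^1$ our map sends each copy of $\P^1$ isomorphically to the corresponding line, taking $\infty$ to $P_i$. This set is therefore a torsor over the blow-up of $\P^2$ at $P_i$. Its intersection with $Y^s$ is the part lying over the complement of the other $P_{i'}$. These intersections cover $Y^s$, and the torsors glue.

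Surjectivity in type III follows from Hilbert's Theorem 90. In the other types a fibre of $\pi$ is a $\PGL_2$-torsor with an equivariant map to $Y$. The associated conic thus has a point over $F\otimes k'$. This algebra has odd degree, so the torsor is trivial.
\end{proof}

We regard $U$ as an open subset of $S$, and put $Y^\circ=\pi^{-1}(U)$. Thus $U(k)=G(k)\backslash Y^\circ(k)$. In types I and II the points of $Y^\circ$ have distinct coordinates. In type II no element of $G$ takes four of these coordinates to the corresponding $\theta_i$, because the conics through $\pi(\theta)$ become lines on $X$. In type III the points of $Y^\circ$ have finite coordinates, and agree with no element of $\Lambda$ in $n-2$ of them.

Let $\mathcal T_j$ be the line bundle on $S$ obtained by descent from $\det T_{Y_j}$. In type III let $\mathcal A$ be the descent of the trivial bundle on which $g$ acts by $a(g)^{-1}$. We define line bundles on $X$, and integers $w$ and $\iota$, as follows.
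\[
\begin{array}{c|c|c|c|c}
\text{Type}&D_0&D_j\ (1\le j\le r)&w&\iota\\\hline
\text{I}&\text{omitted}&\mathcal T_j&0&2^{r-1}\\
\text{II}&C&\mathcal T_j-n_jC&4&2^{r-1}\\
\text{III}&\mathcal A&\mathcal T_j&n-3&2^r
\end{array}
\]
Let $\mathfrak g$ be the Lie algebra of $G$, and fix a generator of $\det\mathfrak g$. The exact sequence $0\to\mathfrak g\otimes\O_{Y^s}\to T_{Y^s}\to\pi^*T_S\to0$ then gives an isomorphism
\begin{equation}\label{canonical}
-K_X\cong wD_0+D_1+\dots+D_r.
\end{equation}

\begin{lemma}\label{picard}
The classes in the table form a basis for a subgroup of index $\iota$ in $\Pic X$. For $j\ge1$ we have $D_j=\sum_{i\in I_j}(-K_X-2Q_i)$. In type III we have $D_0=E-L$ and $D_j+n_jD_0=2\sum_{i\in I_j}E_i$.
\end{lemma}

\begin{proof}
In types I and II the complement of $Y^s$ has codimension $2$. So $\Pic S$ is the group of linearisable classes in $\Pic Y=\Z^r$, namely those of even total degree. It has index $2$ in $\Z^r$, while the $\mathcal T_j$ generate $(2\Z)^r$. The descent of the tangent bundle of the $i$th factor has degree $2$ on $Q_i$ and degree $0$ on the other four conics. The same is true of $-K_S-2Q_i$, and the conics span $\Pic\bar S\otimes\Q$. This proves the lemma in these types.

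In type III, a general linear form in $\sum y_iP_i$ is a rational section of $-\mathcal A$ with divisor of class $L-E$. The vector field $\partial/\partial y_i$ is multiplied by $a(g)$ under $g$, and vanishes doubly at $y_i=\infty$. This gives the last two formulae, and the rest follows from them.
\end{proof}

We use the coordinates $\beta_j=\langle D_j,\beta\rangle$ on $V$, with $\beta_0=0$ in type I. Thus $\kappa(\beta)=w\beta_0+\beta_1+\dots+\beta_r$. Call an index $j\ge1$ \emph{long} for $\beta$ if $\beta_j>0$ and, in type III, also $\beta_j+n_j\beta_0>0$.

\begin{lemma}\label{chambers}
There are finitely many presentations of $X$ with the following property. For each non-zero $\beta\in\cE$, one of them has $\beta_j\ge0$ for all $j\ge1$ and satisfies one of these conditions.
\begin{itemize}
\item[(a)] Some index is long.
\item[(b)] The type is III, $\beta_0<0$, and $\beta_j+n_j\beta_0=0$ for all $j\ge1$.
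\item[(c)] The type is II, and $\beta_j=0$ for all $j\ge1$.
\end{itemize}
Outside finitely many hyperplanes every index is long, and $\beta_0>0$ in type II. If $X$ is quartic, intersection with $-K_X$ falls under \textup{(c)}.
\end{lemma}

\begin{proof}
Lemma \ref{picard} gives $\beta_j+n_j\beta_0\ge0$ in type III. So any presentation of type III with $\beta_0<0$ has $\beta_j>0$ for all $j\ge1$, and satisfies (a) or (b).

Let $X$ be quintic, and take a presentation of type I. For $i\ne i'$ the class $-K_X-Q_i-Q_{i'}$ is that of a line. Hence $\langle-K_X-2Q_i,\beta\rangle<0$ for at most one $i$. If there is no such $i$ then (a) holds. Otherwise $Q_i$ is Galois invariant. Contracting the four lines that are sections of $Q_i$ gives a presentation of type III, in which this class is $2L-E$. Then $D_0=-K_X-2Q_i$, so $\beta_0<0$.

Let $X$ be quartic. Its ten conic classes form five pairs $\{Q,-K_X-Q\}$, so there are $32$ ways to choose one class from each pair. A line $l$ gives two such choices, namely $\{Q:Q\cdot l=0\}$ and $\{Q:Q\cdot l=1\}$. Their sums are $-2K_X+2l$ and $-3K_X-2l$. As $K_X$ is not divisible by $2$, the $16$ lines give each choice exactly once. A Galois stable choice therefore comes from a line $l$ defined over $k$. In the first case we contract $l$, and obtain a presentation of type II by Lemma \ref{torsor}. In the second we contract the five lines meeting $l$, and obtain one of type III. In both cases the $Q_i$ are the chosen classes.

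Start from the presentation of type II given by a line over $k$. If (c) fails, replace $Q_i$ by $-K_X-Q_i$ for $i\in I_j$ whenever $\beta_j<0$. This changes the sign of $D_j$. The new presentation has $\beta_j\ge0$ for all $j\ge1$, with strict inequality for some $j$, so (a) or (b) holds. The last two assertions follow from Lemma \ref{picard} and the identity $K_X\cdot(K_X+2Q_i)=0$ in degree $4$.
\end{proof}

\subsection{The leading constant}
From now on we work with one presentation. We fix a large finite set $\Sigma$ of places, containing the archimedean places and generating the class group. Outside $\Sigma$ we require that $q$ be large, that $F$ be unramified, and that all the data above have good reduction. In particular the $\theta_i$ are integral and distinct modulo $p$, and the $P_i$ remain in general position.

The height $\h$ puts a Lipschitz metric on each $D_j$, and we require this to be the model metric outside $\Sigma$. We give $-K_X$ the metric induced by \eqref{canonical}. By the product formula this changes neither $H$ nor Peyre's constant.

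Normalise the measure on $k_\Sigma=\prod_{v\in\Sigma}k_v$ so that the $\Sigma$-integers have covolume $1$. The metric on $-K_X$ then defines a measure $\omega_X$ on $X(k_\Sigma)$. The Artin $L$-function $L(s)$ of $\Pic\bar X$ is $\zeta_F(s)$ in type I, and $\zeta_k(s)\zeta_F(s)$ otherwise. A star will denote the leading coefficient at $s=1$ after the Euler factors in $\Sigma$ have been removed. Then
\begin{equation}\label{peyre}
\begin{split}
\alpha(X)&=\frac1{(\rho-1)!}\int_\cE e^{-\kappa(\beta)}\d\beta,\\
\tau(X)&=L^*\,\omega_X(X(k_\Sigma))\prod_{p\notin\Sigma}\frac{\#X(\F_p)}{q^2L_p(1)}.
\end{split}
\end{equation}
Since $X$ is rational over $k$, the Brauer group contributes nothing further.

Each $\det T_{Y_j}$ has a \emph{standard} metric. For this the constant section $\partial_j$, given by a fixed $k$-basis of $F_j$, has norm $\prod_{i\in I_j}\max(1,|y_i|_v)^{-2}$. We assume that the basis is an integral basis outside $\Sigma$. Let $\omega_Y$ be the resulting measure on $Y(k_\Sigma)$, and let $\tau_j$ be Peyre's measure on $Y_j(\A)=\P^1(\A_{F_j})$. Then $\prod\tau_j$ is the product of $\zeta_F^*\omega_Y$ with measures on $Y(k_p)$, for $p\notin\Sigma$, which give each residue class the mass $q^{-n}\zeta_{F,p}(1)^{-1}$.

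\subsection{Lattices}
For $g\in\PGL_2(\bar k_v)$ and $\xi\in\P^1(\bar k_v)$, represented by a matrix and a vector, put
\[
J_v(g,\xi)=\frac{\|g\xi\|_v^2}{|\det g|_v\,\|\xi\|_v^2}.
\]
The map $g$ divides the standard norm of a tangent vector at $\xi$ by $J_v(g,\xi)$. In particular $J_v$ is a cocycle. If $|s|_p\le1$, and $s,\xi$ are defined over an unramified extension of $k_p$, then
\begin{equation}\label{step}
J_p\Big(\frac{\,\cdot\,-s}{\varpi},\xi\Big)=\begin{cases}q^{-1}&\text{if }\xi\equiv s\bmod p,\\q&\text{otherwise.}\end{cases}
\end{equation}

For $\gamma\in\PGL_2(\A_{F_j})$ and $y\in Y_j(k)$ we define
\[
H_j(\gamma;y)=\prod_v\prod_{i\in I_j}\frac{\|\gamma_{v,i}y_i\|_v^2}{|\det\gamma_{v,i}|_v},\qquad H_j^{\min}(\gamma)=\min_yH_j(\gamma;y).
\]
We use the same notation for $\gamma\in\PGL_2(\A_F)$ and $y\in Y(k)$, taking $j$th components.

\begin{lemma}\label{upper}
The following estimates are uniform in $\gamma$.
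\begin{enumerate}
\item We have $H_j^{\min}(\gamma)\ll1$, and $H_j(\gamma;y)H_j(\gamma;y')\gg1$ for $y\ne y'$.
\item There are $O(1+R)$ points $y\in Y_j(k)$ with $H_j(\gamma;y)\le R$.
\item If $R\ge1$, then $O(R^{1-1/n_j})$ of these points lie in any given hypersurface of $Y_j$ of bounded degree.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $d=[F_j:\Q]$. By reduction theory
\begin{equation}\label{reduction}
\gamma=c\,a_t\gamma_0,
\end{equation}
where $c$ lies in a fixed compact set, $\gamma_0\in\PGL_2(F_j)$, and $a_t=\diag(t^{-1},t)$ at each archimedean place, with $t\ge1$. So we may take $\gamma=a_t$. The point $(1:0)$ has height $t^{-2d}$, and every other point has height at least $t^{2d}$. This gives (1).

A point of height at most $R$ has coordinates $(u_1,u_2)$ generating one of finitely many ideals. After multiplying by a unit, all conjugates of $u_l$ are $O(R_l)$, where
\begin{equation}\label{sides}
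R_1=R^{1/2d}t,\qquad R_2=R^{1/2d}t^{-1}.
\end{equation}
If $u_2\ne0$ then $R_2\gg1$, and there are $O((R_1R_2)^d)=O(R)$ such pairs. This gives (2).

For (3) choose an unramified $p$ with $q\asymp R^{1/n_j}$. The points $\gamma_py$ lie on a hypersurface of bounded degree, and so in $O(q^{n_j-1})$ residue classes. By \eqref{step} we can alter $\gamma_p$ so as to divide all heights in a given class by $q^{n_j}$. Each class therefore contains $O(1)$ of our points, by (2).
\end{proof}

Put $\cY_j=Y_j(\A)\times\R$, with the measure $\mathrm d\nu_j=\frac12e^t\d\tau_j\d t$. This measure is invariant under the action
\[
\gamma(y,t)=\Big(\gamma y,\ t+\sum_{v,i}\log J_v(\gamma_{v,i},y_{v,i})\Big)
\]
of $\PGL_2(\A_{F_j})$. Let $T\ge2$. A function on a product of spaces $Y_j(\A)$ and a real vector space is \emph{$T$-regular} if it has three properties.
\begin{itemize}
\item It is invariant under a principal congruence subgroup whose level has norm at most $T$.
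\item It vanishes unless the real variable has norm at most $\log T$.
\item It is bounded by $T$, and has Lipschitz constant at most $T$ in the archimedean and real variables.
\end{itemize}

\begin{lemma}\label{schanuel}
Let $\Phi$ be $T$-regular on $\cY_j$, and let $R\ge1$. Then
\[
\sum_{y\in Y_j(k)}\Phi\Big(\gamma y,\log\frac{H_j(\gamma;y)}R\Big)=R\int\Phi\d\nu_j+O\Big(T^{O(1)}R\big(RH_j^{\min}(\gamma)\big)^{-\delta}\Big),
\]
uniformly in $\gamma$. This remains true if we omit any set of points contained in a hypersurface of bounded degree.
\end{lemma}

\begin{proof}
The last assertion follows from Lemma \ref{upper}. By the same lemma we may assume that $RH_j^{\min}(\gamma)$ is large. In \eqref{reduction} we can absorb $\gamma_0$ into $y$ and $c$ into $\Phi$, so we take $\gamma=a_t$. Then $RH_j^{\min}(\gamma)=R_2^{2d}$ in the notation \eqref{sides}.

Choose representatives $\mathfrak a$ of the ideal classes of $F_j$, and a smooth partition of unity for the action of the units. The sum becomes
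\[
\sum_{\mathfrak a}\ \sum_{(u_1,u_2)=\mathfrak a}\Psi_{\mathfrak a}(u_1,u_2;u_1/R_1,u_2/R_2).
\]
Here $\Psi_{\mathfrak a}$ does not depend on $R$ or $t$. In its first two variables it is periodic modulo an ideal of norm $T^{O(1)}$. In the last two, which lie in $F_j\otimes\R$, its size, support and Lipschitz constant are bounded by $T^{O(1)}$.

The terms with $u_1u_2=0$ contribute $O(T)$. In the others we use M\"obius inversion, which introduces the conditions $u_1,u_2\in\mathfrak{ae}$ for integral ideals $\mathfrak e$. There are $O(K^d/\Nm\mathfrak e)$ non-zero elements of $\mathfrak{ae}$ with all conjugates at most $K$. So the ideals with $\Nm\mathfrak e>M$ contribute $O(T^{O(1)}R/M)$. For each remaining ideal we have a Riemann sum, which differs from the corresponding integral by $O((TM)^{O(1)}R/R_2)$.

Take $M$ to be a small power of $R_2$, and complete the sum over $\mathfrak e$. We obtain $R\,\mathcal J(\Phi)+O(T^{O(1)}RR_2^{-\delta})$, where $\mathcal J(\Phi)$ is independent of $R$ and $t$. To identify it, take $t=1$ and let $R\to\infty$. Schanuel's theorem with equidistribution \cite[\S6.2]{Pey95} says that the points of $\P^1(F_j)$ of anticanonical height at most $R$, each given mass $1/R$, converge weakly to $\frac12\tau_j$. Hence $\mathcal J(\Phi)=\int\Phi\d\nu_j$.
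\end{proof}

\section{Upper bounds via lattices}

\subsection{Models}
In type II a \emph{level} is a non-zero ideal $\fc\subset\O$ prime to $\Sigma$. In the other types the only level is $\fc=\O$. Let $z_\fc\in\PGL_2(\A_F)$ have the component
\begin{equation}\label{zoom}
y\mapsto\varpi^{-m}(y-\theta)
\end{equation}
at $p$ if $p^m\|\fc$ with $m\ge1$, and be trivial elsewhere. A \emph{model} is a pair $(\fc,g)$ with $g\in G(\A)$. We always write $\gamma=z_\fc g$. We put $t_0=\log|a(g)|$ in type III, and $t_0=\log\Nm\fc$ otherwise. For $y\in Y(k)$ let $\h(\fc,g,y)\in V$ be the vector with coordinates
\[
t_0,\quad\log H_1(\gamma;y),\ \dots,\ \log H_r(\gamma;y).
\]

We give $G(\A)$ a right-invariant measure $\mathrm dg$. On $G(k_\Sigma)$ it comes from our generator of $\det\mathfrak g$, and $G(\O_p)$ has volume $1$ for $p\notin\Sigma$. Models of level $\fc$ receive the measure $\#G(\O/\fc)\d g$. Let $\cM$ be the space of models modulo right multiplication by $G(k)$.

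The Tamagawa number of $\PGL_2$ is $2$ (see \cite{Wei82}). So in types I and II we have
\begin{equation}\label{massP}
\vol(G(\A)/G(k))=2\prod_{p\notin\Sigma}(1-q^{-2})^{-1}.
\end{equation}
In type III we have $\mathrm dg=\mathrm d^\times a\d\ell$. For given $a\in\A^\times/k^\times$ the variable $\ell$ runs over $\Lambda(\A)/a\Lambda(k)$, which has volume $|a|^w$. Hence
\begin{equation}\label{massA}
\int_\cM f(t_0)=\zeta_k^*\int_\R f(t)e^{wt}\d t.
\end{equation}
In every type, the part of $\cM$ with $t_0\le t$ has measure $O(e^{wt})$.

Let $p\notin\Sigma$ and $p^m\|\fc$, with $m\ge0$. The model is \emph{good} for $y$ at $p$ if $g_py\in Y^s(\O_p)$ and, in type II, also
\[
g_py\equiv\theta\bmod p^m,\qquad\pi(y)\not\equiv\pi(\theta)\bmod p^{m+1}.
\]
Otherwise it is \emph{bad}. Being bad means that $\gamma_py$ reduces into a certain set $\cB_p(m)\subset Y(\F_p)$. For $m=0$ this is the complement of $Y^s$, together with the orbit of $\theta$ in type II. For $m\ge1$ it consists of the points with an infinite coordinate, together with the span of $1,\theta,\theta^2$. Indeed this span is the kernel of $\mathrm d\pi$ at $\theta$. Thus
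\begin{equation}\label{baddensity}
\#\cB_p(0)\ll q^{n-2},\qquad\#\cB_p(m)\ll q^{n-1}\quad(m\ge1).
\end{equation}

Let $G(p^m)$ be the kernel of $G(\O_p)\to G(\O/p^m)$. A \emph{local model} is a pair $(m,G(p^m)g_p)$, and each local model has measure $1$. Conjugation by \eqref{zoom} takes $G(p^m)$ to integral matrices. So goodness depends only on the local model, and the same is true of
\[
\Theta_p=q^{wm}|a(g_p)|_p^w\prod_{i\in I}J_p(\gamma_{p,i},y_i),
\]
where $a=1$ in types I and II. This is the factor that $p$ contributes to $\exp\kappa(\h(\fc,g,y))$.

\begin{lemma}\label{tree}
Let $p\notin\Sigma$ and $y\in Y^\circ(k_p)$. There is exactly one good local model. For any local model, let $\Delta_p$ be the ratio of its $\Theta_p$ to that of the good one. Then $\Delta_p\ge q$ for every bad model, and
\[
\sum_{\mathrm{bad}}\Delta_p^{-3/4}\ll\begin{cases}q^{-9/4}&\text{if $\pi(y)$ reduces into $U(\F_p)$,}\\q^{-3/4}&\text{always.}\end{cases}
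\]
\end{lemma}

\begin{proof}
By the theorems of Lang and Hensel, $Y^s(\O_p)\to S(\O_p)$ is surjective. Its fibres are orbits of $G(\O_p)$. We may therefore assume $y\in Y^s(\O_p)$. We shall arrange the local models in a tree, whose root is the unique good model, with the following properties.
\begin{itemize}
\item[(i)] Each edge directed away from the root multiplies $\Theta_p$ by $q^f$, with $f$ odd and $1\le f\le9$.
\item[(ii)] Each vertex has $O(1+q^{(f-3)/2})$ outgoing edges of exponent $f$.
\item[(iii)] If $y$ reduces into $Y^\circ$, no edge at the root has exponent $1$.
\end{itemize}
The sum of $q^{-3f/4}$ over the edges leaving a vertex is then $O(q^{-3/4})$, and so at most $\frac12$. At the root it is $O(q^{-9/4})$ in the situation of (iii). Summing a geometric series gives the lemma. We compute all exponents from \eqref{step}.

\emph{Type I.} We use the Bruhat--Tits tree $G(\O_p)\backslash G(k_p)$, rooted at the trivial coset. The edges at the vertex $g$ correspond to the points of $\P^1(\F_p)$. If $l$ coordinates of $gy$ reduce to the given point, then $f=5-2l$. For an edge directed away from the root, the corresponding $l$ coordinates of $y$ are congruent modulo $p$. Hence $l\le2$, and $l\le1$ in the situation of (iii). At most five edges at a vertex have $l\ge1$, which gives (ii).

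\emph{Type II.} The models with $m=0$ form the tree just described. We join each $(m+1,G(p^{m+1})g)$ to its parent $(m,G(p^m)g)$. Passing from parent to child multiplies $\Theta_p$ by $q^{9-2l}$, where $l$ is the number of $i$ with $(gy)_i\equiv\theta_i\bmod p^{m+1}$.

The children of a vertex are parametrised by $G(\F_p)$ if $m=0$, and by $\mathfrak g(\F_p)$ otherwise. The $\theta_i$ are distinct modulo $p$, and $\PGL_2$ is sharply $3$-transitive. So $l$ given congruences confine the parameter to a linear variety of dimension $\max(0,3-l)$. This gives (ii).

A child with $l=5$ has $gy\equiv\theta\bmod p^{m+1}$, whence $g\in G(\O_p)$. Such a model exists if and only if $\pi(y)\equiv\pi(\theta)\bmod p^{m+1}$, and it is then unique. The edges with $l=5$ thus form a finite path, possibly empty, starting at $(0,G(\O_p))$. Its end is the unique good model. Taking this as the root reverses just these edges, and gives them exponent $1$. This proves (i). In the situation of (iii) the path is empty and the children of the root have $l\le3$.

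\emph{Type III.} The coset $G(\O_p)g$ corresponds to the ball $g^{-1}\Lambda(\O_p)$ in $\Lambda(k_p)$. We join each ball to its $q^{n-3}$ maximal proper sub-balls, and take $\Lambda(\O_p)$ as the root. Passing to a sub-ball multiplies $\Theta_p$ by $q^{2(n-l)-3}$. Here $l$ is the number of integral coordinates of $gy$, where $g$ defines the smaller ball. There are $O(1+q^{n-3-l})$ sub-balls with a given $l$, which gives (ii).

Suppose the smaller ball contains the root. Then $l\ge n-1$, since at most one $y_i$ is not integral. This edge is directed towards the larger ball, so its exponent is $1$ or $3$. Every other edge is directed towards the smaller ball, and we need $l\le n-2$. If that ball is strictly inside the root, this holds because $y$ reduces into $Y^s$. If it is disjoint from the root, its centre has at least four coordinates of maximal absolute value. The four corresponding discs contain no integral point, so $l\le n-3$. Finally, in the situation of (iii), the edges at the root have $l=n$ or $l\le n-3$.
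\end{proof}

\subsection{Heights}
Let $Y'$ be $Y^s$, with the orbit of $\theta$ removed in type II. On $Y'$ the pull-back of $D_j$ is $\det T_{Y_j}$ for $j\ge1$, and that of $D_0$ is trivial. In type II these identifications use the canonical section of $\O_X(C)$. We write $d_v$ for the norm of this section at $v$. It is comparable to the distance from $\pi(\theta)$ in $S(k_v)$, measured with $|\cdot|_v$.

Each of these pull-backs has a standard metric, and also a metric coming from $X$. Let $\lambda_j$ be the sum over $v\in\Sigma$ of the logarithm of the ratio of the first to the second. This defines a map $\lambda:Y'(k_\Sigma)\to V$. In types I and III it is bounded on compact sets. In type II, within any compact subset of $Y^s(k_\Sigma)$, we have
\begin{equation}\label{lambda}
\lambda_0=-\sum_{v\in\Sigma}\log d_v,\qquad\lambda_j=-n_j\lambda_0+O(1)\quad(j\ge1).
\end{equation}

\begin{lemma}\label{heights}
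If $y\in Y^\circ(k)$ and $(\fc,g)$ is good for $y$ at every $p\notin\Sigma$, then
\[
\h(\pi(y))=\h(\fc,g,y)+\lambda(g_\Sigma y).
\]
Moreover, for measurable $f\ge0$ on $Y'(k_\Sigma)$ we have
\begin{equation}\label{fubini}
\int fe^{-\kappa(\lambda)}\d\omega_Y=\int_{X(k_\Sigma)}\int_{G(k_\Sigma)}f(gy_x)\d g\d\omega_X(x),
\end{equation}
where $y_x$ is any point above $x$.
\end{lemma}

\begin{proof}
The height attached to a line bundle is the inverse of the product of the norms of a non-zero rational vector in the fibre. The metrics coming from $X$ are $G$-invariant, so at each place we may first move the vector by $g_v$. This divides its standard norm by $\prod_{i\in I_j}J_v(g_v,y_i)$ in the case of $\mathcal T_j$, and by $|a(g_v)|_v$ in the case of $\mathcal A$.

For $p\notin\Sigma$ the point $g_py$ lies in $Y^s(\O_p)$, where the model metrics on $\mathcal T_j$ and $\mathcal A$ are the standard ones. In type II we also have $d_p=q^{-m}$, and $J_p(z_\fc,(g_py)_i)=q^{-m}$ for every $i$. These account for the multiples of $C$ in $D_0$ and $D_j$. At the places of $\Sigma$ the discrepancy is $\lambda$, by definition.

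The formula \eqref{fubini} is integration along the fibres of $\pi$, using the isomorphism \eqref{canonical}. Note that the vector fields given by $\mathfrak g$ are right-invariant on each orbit $g\mapsto gy$.
\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{ub}
For every $\beta\in V$, the number of $x\in U(k)$ with $|\h(x)-\beta|\le1$ is
\[
\ll e^{\kappa(\beta)}\prod_{j=1}^r(1+e^{-\beta_j}).
\]
In type II, if we also require $d_v(x)\le2/T$ for some $v\in\Sigma$, the bound may be divided by $T$.
\end{proposition}

\begin{proof}
Choose $y\in Y^\circ(k)$ above each $x$, and use the good local models outside $\Sigma$. In types I and III, take those $g_\Sigma$ which move $y$ into a fixed large compact subset of $Y^s(k_\Sigma)$. They have measure $\gg1$, and $\h(\fc,g,y)=\beta+O(1)$ by Lemma \ref{heights}. After unfolding, our count is
\[
\ll\int_\cM\#\{y\in Y(k):\h(\fc,g,y)=\beta+O(1)\}\ll e^{w\beta_0}\prod_j(1+e^{\beta_j}),
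\]
by Lemma \ref{upper}.

In type II, fix $\varpi_v\in k_v$ with $q_v=|\varpi_v|_v^{-1}>1$ for each $v\in\Sigma$. Sort the points by integers $m_v\ge0$ such that $d_v(x)\asymp q_v^{-m_v}$, taking $m_v=0$ unless $d_v(x)$ is small. Put $M=\prod q_v^{m_v}$. The map $\pi$ is a submersion with fibres of dimension $3$. So there is a set of $g_\Sigma$ of measure $\gg M^{-3}$ for which $g_\Sigma y$ lies in a fixed compact subset of $Y^s(k_\Sigma)$, and $g_vy$ is within $O(q_v^{-m_v})$ of $\theta$ whenever $m_v>0$.

At these places we insert the component $y\mapsto\varpi_v^{-m_v}(y-\theta)$ into $z_\fc$. This multiplies $H_j(\gamma;y)$ by a factor $\asymp M^{-n_j}$. By \eqref{lambda} we now have $H_j(\gamma;y)\asymp e^{\beta_j}$ and $M\,\Nm\fc\asymp e^{\beta_0}$. Unfolding as before, the count for given $(m_v)$ is
\[
\ll M^3\sum_{\Nm\fc\ll e^{\beta_0}/M}(\Nm\fc)^3\prod_j(1+e^{\beta_j})\ll M^{-1}e^{4\beta_0}\prod_j(1+e^{\beta_j}).
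\]
Summing over the $m_v$ proves both assertions.
\end{proof}

The effective cone is generated by sums of conjugate lines, whose heights are bounded below on $U(k)$. Hence $n_\psi$ is supported within a bounded distance of $\cE$. For such $\beta$, Lemma \ref{chambers} supplies a presentation with $\beta_j\ge-O(1)$ for all $j\ge1$. This proves the first assertion of Theorem \ref{boxes}. Covering by unit balls, we also obtain
\begin{equation}\label{linear}
N(U,B)\ll B^{1+\ep}.
\end{equation}

\section{The sieve and the main term}

We write $B=e^{\kappa(\beta)}$, and introduce a parameter $T$. We assume from now on that
\begin{equation}\label{range}
2\le T\le B,\qquad|\beta|\ll\log B,\qquad\beta_j\ge-\tfrac1{10}\log T\quad(1\le j\le r).
\end{equation}

\subsection{Removing the bad models}
The space $Y^s(k_\Sigma)$ is a principal $G(k_\Sigma)$-bundle over the compact space $S(k_\Sigma)$. So we can fix a smooth, compactly supported $W\ge0$ on it such that $\int W(gy)\d g=1$ for every $y$. Here smooth means locally constant at the finite places.

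In type II let $\chi_T=\prod_{v\in\Sigma}\chi(Td_v)$, where $\chi:\R\to[0,1]$ is smooth, vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. In the other types let $\chi_T=1$. Write $m_p$ for the exponent of $p$ in $\fc$. For a square-free ideal $\fd$ prime to $\Sigma$, define a function on $Y(\A)\times V$ by
\[
\Phi_{\fc,\fd}(y,t)=W(y_\Sigma)\,\chi_T(\pi(y_\Sigma))\,\psi\big(t+\lambda(y_\Sigma)\big)\prod_{p\mid\fd}\mathbf 1_{\cB_p(m_p)}(y_p\bmod p),
\]
extended by zero outside $Y'(k_\Sigma)$.

If $\Nm\fd\le T$ then $\Phi_{\fc,\fd}$ is $T^{O(1)}$-regular. Indeed $\lambda\ll\log T$ on its support, by \eqref{lambda}. Moreover the metrics are Lipschitz on $X$, and the inverse of $X\to S$ expands distances by at most $T^{O(1)}$ where $d_v\ge1/T$. We put
\begin{equation}\label{Sdef}
\cS(\beta)=\sum_{\Nm\fd\le T}\mu(\fd)\int_\cM\ \sum_{y\in Y^\circ(k)}\Phi_{\fc,\fd}\big(\gamma y,\h(\fc,g,y)-\beta\big).
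\end{equation}

\begin{proposition}\label{sieve}
Under \eqref{range} we have $Bn_\psi(\beta)=\cS(\beta)+O(B^{1+\ep}T^{-1/4})$.
\end{proposition}

\begin{proof}
Suppose first that we sum over all $\fd$ in \eqref{Sdef}. This picks out the models which are good at every $p\notin\Sigma$. By Lemmas \ref{tree} and \ref{heights}, the result unfolds to $\sum_{x\in U(k)}\chi_T(x)\psi(\h(x)-\beta)$. By Proposition \ref{ub} this is $Bn_\psi(\beta)+O(BT^{-1/2})$.

It remains to bound the terms with $\Nm\fd>T$ in absolute value. We unfold again, fix $x$, and put $\Delta=\prod_{p\notin\Sigma}\Delta_p$. A non-zero term has $H(x)\Delta\asymp B$ by Lemma \ref{heights}, and $\Delta\ge\Nm\fd>T$ by Lemma \ref{tree}. Each model occurs for $O(B^\ep)$ ideals $\fd$.

The primes at which $x$ does not reduce into $U$ have a product of norm $O(H(x)^{O(1)})$. So Lemma \ref{tree} shows that the sum of $\Delta^{-3/4}$ over all collections of local models is $O(H(x)^\ep)$. The terms in question therefore contribute
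\[
\ll B^{2\ep}\sum_{\substack{x\in U(k)\\H(x)\ll B/T}}\Big(\frac B{H(x)}\Big)^{3/4}\ll B^{1+3\ep}T^{-1/4},
\]
by \eqref{linear}.
\end{proof}

\subsection{Evaluating the main term}
The $j$th component of $y$ enters \eqref{Sdef} through the point $(\gamma y,\log H_j(\gamma;y))$ of $\cY_j$. Let $\cS^{\mathrm{main}}(\beta)$ be the result of replacing the sum over $y$ by the integral over $\cY=\prod\cY_j$, with respect to $\nu=\prod\nu_j$.

\begin{proposition}\label{mainterm}
Under \eqref{range} we have
\[
\frac{\cS^{\mathrm{main}}(\beta)}B=\tau(X)\int_V\psi(t)e^{\kappa(t)}\d t+O(B^\ep T^{-1/2})+O(T^{O(1)}e^{-\delta\beta_0}),
\]
where the last term occurs only in type II.
\end{proposition}

\begin{proof}
Put $\sigma_p(m)=q^{-n}\#(Y(\F_p)\setminus\cB_p(m))$. We integrate over the places outside $\Sigma$ and sum over $\fd$. By \eqref{baddensity} and Rankin's trick the outcome is $\sigma(\fc)+O((\Nm\fc)^\ep T^{-1/2})$, where
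\[
\sigma(\fc)=\zeta_F^*\prod_{p\notin\Sigma}\zeta_{F,p}(1)^{-1}\sigma_p(m_p).
\]
We next find the distribution of $t_0$ on $\cM$ with the weight $\sigma(\fc)$. Write $\tau'=\tau(X)/\omega_X(X(k_\Sigma))$.

In type I we have $\sigma_p(0)=(1-q^{-2})\#X(\F_p)/q^2$. The total mass is therefore $2\tau'$, by \eqref{massP}. In type III we have $\sigma_p(0)=(1-q^{-1})\#X(\F_p)/q^2$, and \eqref{massA} gives the distribution $\tau'e^{wt}\d t$.

In type II we have $\sigma_p(0)=(1-q^{-2})(\#S(\F_p)-1)/q^2$. For $m\ge1$ we have $\sigma_p(m)=1-q^{-2}$ and $\#G(\O/p^m)=q^{3m}(1-q^{-2})$. Since $\#X(\F_p)=\#S(\F_p)+q$, it follows that
\[
\sum_{m\ge0}\frac{\#G(\O/p^m)\,\sigma_p(m)}{q^{4m}}=(1-q^{-2})\frac{\#X(\F_p)}{q^2}.
\]
Up to a constant factor, $\#G(\O/\fc)\sigma(\fc)/(\Nm\fc)^3$ is multiplicative. Its value at $p^m$ is $1+O(1/q)$, and is the same for all $m\ge1$. It is thus the convolution of $1$ with a function supported on square-free ideals $\mathfrak e$, of size $O((\Nm\mathfrak e)^{\ep-1})$. Weber's estimate for the number of ideals of bounded norm, together with \eqref{massP}, now gives
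\[
\int_{\cM,\ t_0\le t}\sigma(\fc)=2\tau'\,\frac{e^{4t}}4\big(1+O(e^{-\delta t})\big).
\]

In every type the constant we have found is $2^r\iota^{-1}\tau'$. The factor $2^r$ cancels the factors $\frac12$ in the $\nu_j$. By Lemma \ref{picard}, the measure on $V$ is $\iota^{-1}$ times Lebesgue measure in our coordinates. So for fixed $y_\Sigma$, integration over $\cM\times\R^r$ gives
\[
B\,W\chi_Te^{-\kappa(\lambda)}\Big\{\tau'\int_V\psi(t)e^{\kappa(t)}\d t+O(B^\ep T^{-1/2})+O(T^{O(1)}e^{-\delta\beta_0})\Big\},
\]
with the last term present only in type II. Finally \eqref{fubini} shows that
\[
\int W\chi_Te^{-\kappa(\lambda)}\d\omega_Y=\int\chi_T\d\omega_X=\omega_X(X(k_\Sigma))+O(T^{-1}).\qedhere
\]
\end{proof}

\section{Asymptotics via lattices}

In this section we deal with cases (a) and (b) of Lemma \ref{chambers}.

\subsection{Lattices with a short vector}

\begin{lemma}\label{cusp}
Put $f(\gamma)=H_j^{\min}(\gamma)^{-1/2n_j}$. In types I and II the mean of $f(z_\fc g)$ over $G(\A)/G(k)$ is $O(1)$, uniformly in $\fc$. In type III the mean of $f(g)$ over the fibre $t_0=t$ of $\cM$ is $O(1+e^{-t/2})$.
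\end{lemma}

\begin{proof}
We may assume that $\Sigma$ contains a prime $p$, unramified in $F$, with $q\ge144$. Let $s$ run over representatives of $\F_p$, and let $g_s$ be the map $y\mapsto(y-s)/\varpi$. This lies in $G(k_p)$ in every type, because $1\in\Lambda$ in type III. By \eqref{step} the ratio $H_j(g_s\gamma;y)/H_j(\gamma;y)$ lies between $q^{-n_j}$ and $q^{n_j}$. It equals $q^{n_j}$ for all but at most $n_j$ values of $s$.

Suppose that $f(\gamma)$ exceeds a suitable constant. By Lemma \ref{upper}(1) the point of least height for $\gamma$ is then also that for each $g_s\gamma$. So the mean of $f(g_s\gamma)$ over $s$ is at most $6q^{-1/2}f(\gamma)$. It follows that for all $\gamma$ we have
\begin{equation}\label{drift}
\frac1q\sum_sf(g_s\gamma)\le\tfrac12f(\gamma)+O(1).
\end{equation}

In types I and II the function $f(z_\fc g)$ is integrable. Indeed, in the coordinates \eqref{reduction} over $k$, with $d=[k:\Q]$, it is $O_\fc(t^d)$, while the measure is $O(t^{-2d-1}\d t)$. The $g_s$ commute with $z_\fc$ and preserve the measure. The claim follows on integrating \eqref{drift}.

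In type III the fibres are compact. Let $M(t)$ be the mean in question. Left multiplication by $g_s$ carries the probability measure on the fibre over $t$ to that on the fibre over $t+\log q$. Hence $M(t+\log q)\le\frac12M(t)+O(1)$, and $M$ is bounded for $t\ge0$. For $t\le0$ we note that $H_j(g;\infty)=e^{n_jt}$. Then $H_j^{\min}(g)\gg e^{n_jt}$, by Lemma \ref{upper}(1).
\end{proof}

\subsection{Long indices}

\begin{proposition}\label{long}
Suppose that $j$ is long for $\beta^*$. Let $\bb$ be the $j$th coordinate vector. Then for $\beta$ in an open cone containing $\beta^*$, and subject to \eqref{range}, we have
\begin{equation}\label{shift}
\cS(\beta+u\bb)=e^u\cS(\beta)+O(T^{O(1)}B^{1-\delta})\qquad(0\le u\le1).
\end{equation}
If every index is long, then also
\begin{equation}\label{replace}
\cS(\beta)=\cS^{\mathrm{main}}(\beta)+O(T^{O(1)}B^{1-\delta}).
\end{equation}
\end{proposition}

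\begin{proof}
Choose the cone and $c>0$ so that $\beta_j\ge c\log B$, and in type III also $\beta_j+n_j\beta_0\ge c\log B$. Only models with $t_0=\beta_0+O(\log T)$ contribute to \eqref{Sdef}. They have measure $O(T^{O(1)}e^{w\beta_0})$.

Fix $\fd$, the model, and the components of $y$ other than the $j$th. These components must lie in the projection of $Y^\circ$. By Lemma \ref{upper}(2) and \eqref{range}, there are $O(T^{O(1)}\prod_{l\ne j}e^{\beta_l})$ relevant choices for them, the product being over $l\ge1$. The condition $y\in Y^\circ$ then excludes a subset of a hypersurface of bounded degree in $Y_j$.

We apply Lemma \ref{schanuel} with $R=e^{\beta_j}$ and $\delta\le\frac1{10}$, and replace the sum over the $j$th component by an integral. By Lemma \ref{cusp} and H\"older's inequality, the mean of $(RH_j^{\min}(\gamma))^{-\delta}$ over our models is $O(T^{O(1)}B^{-c\delta})$. The total error is therefore $O(T^{O(1)}B^{1-c\delta})$.

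The resulting expression is $e^{\beta_j}$ times a quantity independent of $\beta_j$. This proves \eqref{shift}. If every index is long we treat the components one after another, since a partial integral of a $T$-regular function is $T^{O(1)}$-regular. This proves \eqref{replace}.
\end{proof}

\subsection{Points coming from the plane}

\begin{proposition}\label{plane}
In type III, let $\bb$ have coordinates $-\frac13,\frac{n_1}3,\dots,\frac{n_r}3$, so that $\kappa(\bb)=1$. If \eqref{range} holds and $|\beta-\bb\log B|\le\log T$, then \eqref{shift} holds.
\end{proposition}

\begin{proof}
We may assume that $T$ is at most a small power of $B$, since otherwise the claim follows from Lemma \ref{upper}. The relevant models have $t_0=-\frac13\log B+O(\log T)$, and measure $O(T^{O(1)}B^{1-n/3})$. The relevant points have $H_j(g;y)\le T^{O(1)}B^{n_j/3}$.

We extend the sum in \eqref{Sdef} from $Y^\circ(k)$ to $F$. The new points lie on a fixed hypersurface of $Y$. Applying Lemma \ref{upper} one component at a time, we see that they contribute $O(T^{O(1)}B^{(n-1)/3})$ for each model. This is acceptable.

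For $\eta\in\A_F$ let $\mathbf k(\eta)\in V$ have zeroth coordinate $0$, and $j$th coordinate $2\sum_v\sum_{i\in I_j}\log\max(1,|\eta_{v,i}|_v)$. Then
\[
\h(\O,g,y)=\mathbf k(ay+\ell)-3t_0\bb.
\]
So the inner sum is $\sum_{y\in F}\phi(ay+\ell)$, where
\[
\phi(\eta)=\Phi_{\O,\fd}\big(\eta,\mathbf k(\eta)-3t_0\bb-\beta\big).
\]

The function $\phi$ vanishes unless $|\mathbf k(\eta)|\ll\log T$. This bounds both the archimedean size of $\eta$ and the norm of its denominator by $T^{O(1)}$. Moreover $\phi$ has Lipschitz constant $T^{O(1)}$, and is invariant under translation by $\mathfrak q\widehat\O_F$ for an ideal $\mathfrak q$ of norm $T^{O(1)}$.

The lattice $aF\subset\A_F$ has covolume $e^{nt_0}$. It has a fundamental domain $\mathcal D\times\mathfrak q\widehat\O_F$ in which $\mathcal D$ has diameter $O(T^{O(1)}e^{t_0/[k:\Q]})$. Hence
\[
\sum_{y\in F}\phi(ay+\ell)=e^{-nt_0}\Big\{\int_{\A_F}\phi(\eta)\d\eta+O(T^{O(1)}B^{-\delta})\Big\}.
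\]
By \eqref{massA} we conclude that $\cS(\beta)$ is
\[
\zeta_k^*\sum_{\Nm\fd\le T}\mu(\fd)\int_\R\int_{\A_F}\Phi_{\O,\fd}\big(\eta,\mathbf k(\eta)-3t\bb-\beta\big)e^{-3t}\d\eta\d t+O(T^{O(1)}B^{1-\delta}).
\]
Replacing $\beta$ by $\beta+u\bb$ multiplies this main term by $e^u$.
\end{proof}

\section{Asymptotics via closed orbits}

We come to case (c) of Lemma \ref{chambers}. Throughout this section the presentation has type II. Lemma \ref{schanuel} is now of no use for an individual model, and the saving must come from the average over $g$.

\subsection{Effective equidistribution}
We use the following result of Einsiedler, Margulis and Venkatesh \cite[Thm.~1.3]{EMV09}.

\begin{theorem}\label{emv}
Let $\mathsf G$ be the identity component of the group of real points of a semisimple $\Q$-group, and let $\Gamma\subset\mathsf G$ be a congruence lattice. Let $\mathsf H\subset\mathsf G$ be connected and semisimple without compact factors, and suppose that its Lie algebra has trivial centraliser in that of $\mathsf G$. Then there are $\delta,d,M_0>0$ with the following property. For every closed orbit $\mathsf Hx\subset\mathsf G/\Gamma$ and every $M\ge M_0$, there is a group $\mathsf H\subset\mathsf S\subset\mathsf G$ such that $\mathsf Sx$ is closed of volume at most $M$, and
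\[
\Big|\int_{\mathsf Hx}f-\int_{\mathsf Sx}f\Big|\le M^{-\delta}\,\mathrm{Sob}_d(f)\qquad\text{for all }f\in C_c^\infty(\mathsf G/\Gamma).
\]
\end{theorem}

The integrals are taken with the invariant probability measures, and volumes are defined by a fixed inner product on the Lie algebra. The Sobolev norm $\mathrm{Sob}_d$ is built from the $L^2$-norms of derivatives of order at most $d$, weighted by a fixed power of the height in the cusp.

We call a function on $\SL_2(\A_F)/\SL_2(F)$ \emph{$T$-regular} under conditions parallel to the earlier ones. It must be invariant under a principal congruence subgroup whose level has norm at most $T$. It must vanish whenever some $H_j^{\min}$ is less than $1/T$. Finally its size, and its Lipschitz constant for the left action of $\SL_2(F\otimes\R)$, must be at most $T$. Integrals over adelic quotients in this section are taken with probability measures.

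\begin{proposition}\label{orbits}
Let $\fc$ be a level, and let $c_p$ be any generator of $\fc\O_p$. Let $z\in\SL_2(\A_F)$ have the component $\left(\begin{smallmatrix}1&-\theta/c_p\\0&1\end{smallmatrix}\right)$ at each $p\mid\fc$, and be trivial elsewhere. Then for $T$-regular $f$ we have
\[
\int_{\SL_2(\A)/\SL_2(k)}f(zh)\d h=\int_{\SL_2(\A_F)/\SL_2(F)}f+O\big(T^{O(1)}(\Nm\fc)^{-\delta}\big).
\]
\end{proposition}

\begin{proof}
Write $\mathcal P(f)$ for the left side and $\bar f$ for the integral on the right. Put $\mathsf K=\SL_2(\widehat\O_F)$, $\mathsf G=\SL_2(F\otimes\R)$ and $\mathsf H=\SL_2(k\otimes\R)$.

Suppose first that $f$ is $\mathsf K$-invariant. By strong approximation it is a function on $\mathsf G/\SL_2(\O_F)$. For the same reason $\mathcal P$ is the invariant probability measure on a single closed orbit $\mathsf Hx$. The stabiliser of $x$ in $\mathsf G$ is $\Gamma_z=\SL_2(F)\cap z^{-1}\mathsf Kz$. The hypotheses of Theorem \ref{emv} hold. We claim that every intermediate orbit $\mathsf Sx$ of finite volume, with $\mathsf S\ne\mathsf G$, has
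\begin{equation}\label{volume}
\vol(\mathsf Sx)\gg\Nm\fc.
\end{equation}

In proving this we may take $\mathsf S$ connected. Its Lie algebra is an $\mathfrak{sl}_2(\R)$-submodule of $\mathfrak{sl}_2(F\otimes\R)$, and so equals $\mathfrak{sl}_2(\R)\otimes\mathcal R$ for a subspace $\mathcal R$ containing $k\otimes\R$. Closure under brackets makes $\mathcal R$ a subalgebra, and $\mathsf S=\SL_2(\mathcal R)$. The lattice $\Gamma_z\cap\mathsf S$ is Zariski dense in $\mathsf S$, by Borel's density theorem. Hence $\mathcal R=F'\otimes\R$ for one of the finitely many algebras $k\subset F'\subsetneq F$. By strong approximation for $F'$, the volume of $\mathsf Sx$ is a constant divided by the measure of
\[
\mathsf K'=\SL_2(\A_{F'}^{\mathrm{fin}})\cap z^{-1}\mathsf Kz.
\]

At primes not dividing $\fc$ the factor of $\mathsf K'$ is the group of integral points, to which we give measure $1$. Now let $p^m\|\fc$ with $m\ge1$, and let $\mathfrak p$ be a prime of $F'$ above $p$. Conjugation by $\diag(1,c_p)$ preserves measure. It takes the factor at $\mathfrak p$ to the stabiliser in $\SL_2(F'_{\mathfrak p})$ of the lattices
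\[
\mathcal L_i=\{(u_1,u_2)\in\bar\O_p^2:u_1\equiv\theta_iu_2\bmod p^m\}.
\]
Here $\bar\O_p$ is the ring of integers of $\bar k_p$, and $i$ runs over the maps $F\to\bar k_p$ that extend a fixed map $F'\to F'_{\mathfrak p}\subset\bar k_p$.

If there is only one such $i$, the stabiliser is conjugate under $\mathrm{GL}_2(F'_{\mathfrak p})$ to the integral points, and has measure $1$. If there are two, then $\mathcal L_i+\mathcal L_{i'}=\bar\O_p^2$, because $\theta_i-\theta_{i'}$ is a unit. The stabiliser then consists of integral matrices. It contains $\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$ only when $p^m\mid s$, so it has measure at most $q^{-m}$. Since $F'\ne F$, the second case occurs for some $\mathfrak p$ above each $p$. This proves \eqref{volume}.

We may assume that $\Nm\fc$ is large. Apply Theorem \ref{emv} with $M$ a small constant multiple of $\Nm\fc$. Then $\mathsf S=\mathsf G$. Smoothing $f$ at scale $\ep_0$ changes it by $O(T\ep_0)$, and produces a function of Sobolev norm $(T/\ep_0)^{O(1)}$. Taking $\ep_0$ to be a small negative power of $\Nm\fc$ proves the proposition for $\mathsf K$-invariant $f$.

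For general $f$, let $u_s=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)\in\mathsf H$ for $s\in\R$. For $R\ge2$ put
\[
f_1(x)=\frac1R\int_0^Rf(u_sx)\d s-\bar f,\qquad f_2(x)=\int_{\mathsf K}|f_1(hx)|^2\d h.
\]
The measure $\mathcal P$ is invariant under $u_s$, and $f_1$ is invariant under a subgroup of index $T^{O(1)}$ in $\mathsf K$. Therefore
\[
|\mathcal P(f)-\bar f|^2\le\mathcal P(|f_1|^2)\le T^{O(1)}\mathcal P(f_2).
\]
The function $f_2-|\bar f|^2$ is $\mathsf K$-invariant and $(TR)^{O(1)}$-regular. By the case already proved,
\[
\mathcal P(f_2)=\|f_1\|_2^2+O\big((TR)^{O(1)}(\Nm\fc)^{-\delta}\big).
\]

Congruence quotients of $\SL_2$ over a number field have a spectral gap which is independent of the level (\cite{GJ78}; see also \cite[\S6]{EMV09}). Since $u_s$ is unbounded in every simple factor of $\mathsf G$, the correlation of $f-\bar f$ with its translate by $u_s$ is $O(T^{O(1)}(1+|s|)^{-\delta})$. Thus $\|f_1\|_2^2\ll T^{O(1)}R^{-\delta}$. We finish by taking $R$ to be a small power of $\Nm\fc$.
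\end{proof}

\subsection{Counting near the anticanonical ray}
For a function $\Phi$ on $\cY$, a set $\mathcal Z\subset Y(k)$ and $\gamma\in\PGL_2(\A_F)$, put
\[
\mathcal F_\Phi(\gamma;\mathcal Z)=\sum_{y\in\mathcal Z}\Phi\big(\gamma y,\log H_1(\gamma;y),\dots,\log H_r(\gamma;y)\big).
\]

\begin{lemma}\label{siegel}
If $\Phi$ is $T$-regular, then for every level $\fc$ we have
\[
\int_{G(\A)/G(k)}\mathcal F_\Phi(z_\fc g;Y^\circ(k))\d g=\int\Phi\d\nu+O\big(T^{O(1)}(\Nm\fc)^{-\delta}\big).
\]
\end{lemma}

\begin{proof}
We first treat the full sum $\mathcal F_\Phi(\gamma)=\mathcal F_\Phi(\gamma;Y(k))$. It has $T^{O(1)}$ non-zero terms, by Lemma \ref{upper}(2). It vanishes if some $H_j^{\min}(\gamma)$ is less than a small multiple of $1/T$. For then one point of $Y_j(k)$ has height below $1/T$, and by Lemma \ref{upper}(1) all the others have height above $T$. So $\mathcal F_\Phi$ is $T^{O(1)}$-regular on $\SL_2(\A_F)/\SL_2(F)$.

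The mean of $\mathcal F_\Phi$ over this space is an $\SL_2(\A_F)$-invariant positive functional of $\Phi\in C_c(\cY)$. That group acts transitively on $\cY$, so the mean is a constant multiple of $\int\Phi\d\nu$. To find the constant, take $\Phi$ to be a product and translate it to infinity in each real variable. Lemmas \ref{upper} and \ref{schanuel}, with dominated convergence, show that the constant is $1$. The same mean is obtained for any left translate of $\mathcal F_\Phi$, because $\nu$ is invariant.

The invariant probability measure on $G(\A)/G(k)$ is an average of the translates by $\diag(a,1)$ of the measure coming from $\SL_2(\A)/\SL_2(k)$. Here $a$ runs over the compact group $\A^\times/k^\times\A^{\times2}$. We can take representatives in a fixed compact subset of $k_\Sigma^\times\times\prod_{p\notin\Sigma}\O_p^\times$.

At each $p\mid\fc$ we have
\[
z_{\fc,p}=\begin{pmatrix}1&-\theta/\varpi^m\\0&1\end{pmatrix}\begin{pmatrix}1&0\\0&\varpi^m\end{pmatrix},
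\]
and the second factor may be absorbed into $g$. Moving $\diag(a,1)$ to the left of the first factor replaces $\varpi^m$ by $c_p=a_p\varpi^m$. We may therefore apply Proposition \ref{orbits} to the functions $h\mapsto\mathcal F_\Phi(\diag(a,1)h)$. This proves the formula with $Y(k)$ in place of $Y^\circ(k)$.

To remove the extra points, fix an archimedean place $v$ and a parameter $R\ge2$. Let $\phi:Y(k_v)\to[0,1]$ have Lipschitz constant $R$, equal $1$ on $(Y\setminus Y^\circ)(k_v)$, and vanish at distance more than $1/R$ from this set. Since $\gamma_v=g_v$ preserves $Y^\circ$, the extra points contribute at most $\mathcal F_{|\Phi|\phi}(z_\fc g)$. By what we have proved, the mean of this is
\[
\ll T^{O(1)}\big(R^{-\delta}+R^{O(1)}(\Nm\fc)^{-\delta}\big).
\]
Again we take $R$ to be a small power of $\Nm\fc$.
\end{proof}

\begin{proposition}\label{centre}
In type II, if \eqref{range} holds and $\beta_j\le\log T$ for all $j\ge1$, then \eqref{replace} holds.
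\end{proposition}

\begin{proof}
The relevant levels have $\log\Nm\fc=\frac14\log B+O(\log T)$. The corresponding part of $\cM$ has measure $O(T^{O(1)}B)$. For fixed $\fc$ and $\fd$, the inner sum in \eqref{Sdef} is $\mathcal F_\Phi(z_\fc g;Y^\circ(k))$ for a $T^{O(1)}$-regular function $\Phi$. Now apply Lemma \ref{siegel}, and sum over $\fc$ and $\fd$.
\end{proof}

\section{Completing the proofs}\label{sec:end}

\subsection{Proofs of Theorems \ref{boxes} and \ref{invariance}}
Fix a non-zero $\beta^*\in\cE$, and take the presentation given by Lemma \ref{chambers}. Since $n_\psi$ is bounded we may assume that $B$ is large. We use Proposition \ref{long}, \ref{plane} or \ref{centre}, according as we are in case (a), (b) or (c).

Put $T=B^\eta$, with $\eta>0$ so small that the error $T^{O(1)}B^{1-\delta}$ in that proposition saves a power of $B$. In type II, when $\beta_0^*>0$, we also take $\eta$ small enough for the last error term in Proposition \ref{mainterm}. We then shrink the cone around $\beta^*$ so that \eqref{range} and the other hypotheses hold on it. This is possible because $\beta_j^*\ge0$ for $j\ge1$, because $\beta^*$ is a positive multiple of $\bb$ in case (b), and because $\beta^*_j=0$ for $j\ge1$ in case (c).

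In cases (a) and (b), Theorem \ref{invariance} follows from \eqref{shift} and Proposition \ref{sieve}. Here we use the same $T$ for $\beta$ and for $\beta+u\bb$.

In case (c), the formula \eqref{boxasymp} follows from \eqref{replace} and Propositions \ref{sieve} and \ref{mainterm}. It implies Theorem \ref{invariance}, with any $\bb$ such that $\kappa(\bb)=1$. The same argument gives \eqref{boxasymp} when every index is long and, in type II, $\beta_0^*>0$. By Lemma \ref{chambers} this proves Theorem \ref{boxes}.\qed

\subsection{Proofs of Theorems \ref{main} and \ref{zeta}}
Fix a smooth $\psi_0\ge0$, supported in the unit ball of $V$, with integral $1$. For $|\Re s|\le1$ put $\psi_s(t)=e^{-(1+s)\kappa(t)}\psi_0(t)$, so that $\|\psi_s\|\ll1+|s|$. When $\Re s>0$ we have
\begin{equation}\label{laplace}
Z(1+s)=\int_Vn_{\psi_s}(\beta)e^{-s\kappa(\beta)}\d\beta.
\end{equation}

Finitely many of the open cones in Theorem \ref{invariance} cover $\cE\setminus\{0\}$. Let $\bb_1,\dots,\bb_m$ be the corresponding vectors. For $0<u\le1$ define
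\[
(\nabla_lf)(\beta)=f(\beta+u\bb_l)-f(\beta),\qquad\nabla=\nabla_1\cdots\nabla_m.
\]
The function $\nabla n_{\psi_s}$ is supported within a bounded distance of $\cE$. If $\beta$ is large and lies in this support, then one of our cones, say the $l$th, contains all the translates of $\beta$ that occur in $\nabla$. The operators commute, so we may apply $\nabla_l$ first. This gives
\[
\nabla n_{\psi_s}(\beta)\ll(1+|s|)e^{-\delta\kappa(\beta)}.
\]

Since $\kappa(\bb_l)=1$, the formula \eqref{laplace} yields
\[
(e^{us}-1)^mZ(1+s)=\int_V\nabla n_{\psi_s}(\beta)e^{-s\kappa(\beta)}\d\beta.
\]
The right side is holomorphic for $\Re s>-\delta$, and is $O(1+|s|)$ for $-\delta/2\le\Re s\le1$, uniformly in $u$. For a given $s$ we may take $u=1/(1+|s|)$, and then $|e^{us}-1|\gg\min(1,|s|)$. This proves the continuation and the bound in Theorem \ref{zeta}, and shows that the only possible pole of $Z$ is at $1$.

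Now let $s\to0$ through positive real values. In \eqref{laplace} we may use a fixed weight, since
\[
s^\rho Z(1+s)\int_V\psi(t)e^{(1+s)\kappa(t)}\d t=\int_Vn_\psi(\beta/s)e^{-\kappa(\beta)}\d\beta.
\]
Take $\psi\ge0$ with $\int\psi e^\kappa=1$. By Theorem \ref{boxes}, $n_\psi(\beta/s)$ is bounded and tends to $\tau(X)$ for almost all $\beta\in\cE$. It vanishes when $\beta$ is at distance more than $O(s)$ from $\cE$. Dominated convergence and \eqref{peyre} now give
\[
\lim_{s\to0^+}s^\rho Z(1+s)=\tau(X)\int_\cE e^{-\kappa(\beta)}\d\beta=(\rho-1)!\,\alpha(X)\tau(X).
\]
This is positive, and Theorem \ref{zeta} follows.

Finally we use the Tauberian theorem \cite[Th\'eor\`eme A.1]{CLT01}. It applies to a Dirichlet series with non-negative coefficients which converges for $\Re s>1$, and continues to a larger half-plane with polynomial growth in vertical strips and a single pole at $s=1$. If that pole has leading term $c(s-1)^{-\rho}$, the counting function has the form \eqref{strong}, and $P$ has leading coefficient $c/(\rho-1)!$. Applied to $Z(s)$, this proves Theorem \ref{main}.\qed

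\begin{thebibliography}{DLTT25}

\bibitem[BT98]{BT98} V. V. Batyrev and Y. Tschinkel, Manin's conjecture for toric varieties, \emph{J. Algebraic Geom.} \textbf{7} (1998), 15--53.

\bibitem[BD25]{BD25} C. Bernert and U. Derenthal, Points of bounded height on quintic del Pezzo surfaces over number fields, \emph{Adv. Math.} \textbf{482} (2025), 110561.

\bibitem[BDW26]{BDW26} C. Bernert, U. Derenthal and F. Wilsch, Equidistribution and the torsor method, arXiv:2607.14866.

\bibitem[dlB02]{dlB02} R. de la Bret\`eche, Nombre de points de hauteur born\'ee sur les surfaces de del Pezzo de degr\'e 5, \emph{Duke Math. J.} \textbf{113} (2002), 421--464.

\bibitem[dlBB11]{dlBB11} R. de la Bret\`eche and T. D. Browning, Manin's conjecture for quartic del Pezzo surfaces with a conic fibration, \emph{Duke Math. J.} \textbf{160} (2011), 1--69.

\bibitem[dlBF04]{dlBF04} R. de la Bret\`eche and \'E. Fouvry, L'\'eclat\'e du plan projectif en quatre points dont deux conjugu\'es, \emph{J. reine angew. Math.} \textbf{576} (2004), 63--122.

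\bibitem[Bro22]{Bro22} T. D. Browning, Revisiting the Manin--Peyre conjecture for the split del Pezzo surface of degree 5, \emph{New York J. Math.} \textbf{28} (2022).

\bibitem[BS19]{BS19} T. D. Browning and E. Sofos, Counting rational points on quartic del Pezzo surfaces with a rational conic, \emph{Math. Ann.} \textbf{373} (2019), 977--1016.

\bibitem[Cas15]{Cas15} C. Casagrande, Rank 2 quasiparabolic vector bundles on $\P^1$ and the variety of linear subspaces contained in two odd-dimensional quadrics, \emph{Math. Z.} \textbf{280} (2015), 981--988.

\bibitem[CLT01]{CLT01} A. Chambert-Loir and Y. Tschinkel, Fonctions z\^eta des hauteurs des espaces fibr\'es, in \emph{Rational points on algebraic varieties}, Progr. Math. 199, Birkh\"auser, 2001, 71--115.

\bibitem[DLTT25]{DLTT25} R. Das, B. Lehmann, S. Tanimoto and P. Tosteson, Homological stability and Manin's conjecture, preprint, 2025.

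\bibitem[EMV09]{EMV09} M. Einsiedler, G. Margulis and A. Venkatesh, Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces, \emph{Invent. Math.} \textbf{177} (2009), 137--212.

\bibitem[EM04]{EM04} A. Eskin and G. Margulis, Recurrence properties of random walks on finite volume homogeneous manifolds, in \emph{Random walks and geometry}, de Gruyter, 2004, 431--444.

\bibitem[FMT89]{FMT89} J. Franke, Yu. I. Manin and Y. Tschinkel, Rational points of bounded height on Fano varieties, \emph{Invent. Math.} \textbf{95} (1989), 421--435.

\bibitem[GJ78]{GJ78} S. Gelbart and H. Jacquet, A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{11} (1978), 471--542.

\bibitem[GH24]{GH24} J. Glas and L. Hochfilzer, Rational points on del Pezzo surfaces of low degree, arXiv:2401.04759.

\bibitem[HBL25]{HBL25} D. R. Heath-Brown and D. Loughran, Manin's conjecture for quintic del Pezzo surfaces with a conic bundle structure, arXiv:2506.02829.

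\bibitem[Muk04]{Muk04} S. Mukai, Geometric realization of $T$-shaped root systems and counterexamples to Hilbert's fourteenth problem, in \emph{Algebraic transformation groups and algebraic varieties}, Springer, 2004, 123--129.

\bibitem[Pey95]{Pey95} E. Peyre, Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano, \emph{Duke Math. J.} \textbf{79} (1995), 101--218.

\bibitem[Pey21]{Pey21} E. Peyre, Beyond heights: slopes and distribution of rational points, in \emph{Arakelov geometry and Diophantine applications}, Lecture Notes in Math. 2276, Springer, 2021.

\bibitem[Sal23]{Sal23} P. Salberger, Counting rational points on projective varieties, \emph{Proc. London Math. Soc.} \textbf{126} (2023), 1092--1133.

\bibitem[Sko01]{Sko01} A. N. Skorobogatov, \emph{Torsors and rational points}, Cambridge University Press, 2001.

\bibitem[Tan26]{Tan26} S. Tanimoto, On Manin's conjecture for quartic del Pezzo fibrations, arXiv:2608.28471.

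\bibitem[Ven10]{Ven10} A. Venkatesh, Sparse equidistribution problems, period bounds and subconvexity, \emph{Ann. of Math.} \textbf{172} (2010), 989--1094.

\bibitem[Wei82]{Wei82} A. Weil, \emph{Adeles and algebraic groups}, Progr. Math. 23, Birkh\"auser, 1982.

\end{thebibliography}

\end{document}
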